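\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\title[Asymptotic stability without solitons]{Asymptotically stable Fano manifolds without K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Chow}{Chow}
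\DeclareMathOperator{\Scal}{Scal}

\begin{document}
\begin{abstract}
Let $X$ be a Fano manifold. If $X$ has a K\"ahler-Ricci soliton, then it has quantized K\"ahler-Ricci solitons at all large levels. If moreover its automorphism group is finite, then it is asymptotically Chow stable. We show that both converses are false, by constructing an asymptotically Chow stable Fano manifold with finite automorphism group and no K\"ahler-Einstein metric. For general polarizations we obtain asymptotically Chow stable manifolds without constant scalar curvature K\"ahler metrics in every dimension $n\geq 2$. We also determine which Fano manifolds have a quantized soliton at a given large level. They are the K-semistable ones for which the quantized Futaki invariant is positive on every non-product degeneration with vanishing modified Futaki invariant.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sect:1}
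Let $X$ be an $n$-dimensional Fano manifold. A K\"ahler form $\omega\in c_1(X)$ is a \textbf{K\"ahler-Ricci soliton} if ${\rm Ric}(\omega)-\omega$ is the Lie derivative of $\omega$ along a holomorphic vector field. When this field is zero, $\omega$ is K\"ahler-Einstein. These metrics have finite dimensional counterparts, the balanced metrics, which are hermitian inner products on $H^0(X,-kK_X)$. One speaks of \textbf{asymptotic stability} when balanced metrics exist for all large $k$.

That canonical metrics give asymptotic stability is well understood. Donaldson \cite{Don01} proved that a polarized manifold with discrete automorphism group and a constant scalar curvature K\"ahler (cscK) metric is asymptotically Chow stable. The corresponding result for the anticanonically balanced metrics of \cite{Don09} is in \cite{BBGZ13}. In the presence of vector fields the higher order Futaki invariants are further obstructions \cite{OSY12,DZ12}. Assuming that they vanish, Berman-Witt Nystr\"om \cite{BN14} approximated solitons by \textbf{quantized K\"ahler-Ricci solitons}. Takahashi \cite{Tak15} removed this assumption by letting the vector field depend on $k$; see also \cite{Ioo22}.

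This paper concerns the opposite direction: does asymptotic stability produce a canonical metric, and if not, what does it detect? A soliton exists exactly when $X$ is K-polystable with respect to its soliton vector field \cite{CDS15,Tia15,DS16,BLXZ23}, whereas asymptotic stability is only known to imply K-semistability \cite{RT07,ST19}. So the question is about strictly K-semistable manifolds. The standard examples, Tian's deformations of the Mukai-Umemura threefold, are not asymptotically stable \cite{ST19}. Rubinstein-Tian-Zhang \cite{RTZ21} and Hashimoto \cite{Has21} gave criteria for balanced metrics at a fixed level, in terms of all valuations or all test configurations of that exponent. These do not say what happens on a strictly K-semistable manifold as $k\to\infty$. To our knowledge, no asymptotically Chow stable manifold without a cscK metric was known.

\begin{theorem}\label{theo:1.1}
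\begin{enumerate}[{\rm (1)}]
\item For $n=11$ and for every $n\geq 13$ there is an $n$-dimensional Fano manifold $X$ with finite automorphism group and the following properties. The pair $(X,-K_X)$ is asymptotically Chow stable, and $X$ has a quantized K\"ahler-Ricci soliton at every large level. However, $X$ has no K\"ahler-Ricci soliton, and in particular no K\"ahler-Einstein metric.
\item For every $n\geq 2$ there is an asymptotically Chow stable polarized $n$-fold $(X,L)$, with no nonzero holomorphic vector field, such that $c_1(L)$ contains no cscK metric.
\end{enumerate}
\end{theorem}

The $11$-fold is a $\PP^5$-bundle over the product of two del Pezzo threefolds. The surface is a product of two curves blown up at four points.

Our second result identifies the condition which quantized solitons do detect, on an arbitrary Fano manifold. Let $\T\subset\Aut_0(X)$ be a maximal torus and $\xi$ the soliton vector field. To a $\T$-invariant prime divisor $E$ over $X$ one attaches the modified Futaki invariant $\beta(E)$ and its quantization $\beta_k(E)$; see Section \ref{sect:2}.

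\begin{theorem}\label{theo:1.2}
For every Fano manifold $X$ there is $k_0$ such that, for each $k\geq k_0$, the following are equivalent.
\begin{enumerate}[{\rm (a)}]
\item $X$ has a quantized K\"ahler-Ricci soliton at level $k$, in the sense of \cite{Tak15}.
\item $(X,\xi)$ is K-semistable, and $\beta_k(E)>0$ for every $\T$-invariant prime divisor $E$ over $X$ which satisfies $\beta(E)=0$ and is not of product type.
\end{enumerate}
\end{theorem}

If $(X,\xi)$ is K-polystable there is no divisor to test in (b), and we recover the existence statement of \cite[Theorem 1.2]{Tak15}. In general the divisors in (b) describe K-semistable degenerations of $X$, which may be singular.

For Chow stability we prove the analogous criterion when the degeneration is smooth and of rank one. Let $(\mathcal X,\mathcal L)\to\C$ be a test configuration with fibres $(X_t,L_t)$, where $(X_1,L_1)=(X,L)$ and $\mathcal L$ is relatively ample. Let $N_k$ be the dimension of $H^0(X_0,kL_0)$ and $w_k$ the total weight of $\C^*$ on it. The \textbf{Chow weight} is
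\[
\Chow_k:=F_0-\frac{w_k}{kN_k},\qquad F_0:=\lim_{m\to\infty}\frac{w_m}{mN_m}.
\]

\begin{theorem}\label{theo:1.3}
Suppose that $\mathcal X\to\C$ is smooth, that $H^0(X,T_X)=0$, and that $H^0(X_0,T_{X_0})$ is a line spanned by the generator of the $\C^*$-action. Suppose also that $c_1(L_0)$ contains a cscK metric $\omega_0$. Then $c_1(L)$ contains no cscK metric, and $(X,L)$ is asymptotically Chow stable if and only if $\Chow_k>0$ for all large $k$. In that case the balanced metrics on $X$ converge to $(X_0,\omega_0)$ in the Gromov-Hausdorff sense.
\end{theorem}

The paper is arranged as follows. Section \ref{sect:2} recalls the valuative invariants. We prove Theorem \ref{theo:1.2} in Section \ref{sect:3}, Theorem \ref{theo:1.3} in Section \ref{sect:4} and Theorem \ref{theo:1.1} in Section \ref{sect:5}. There are three main ideas.

(1) The convergence $\beta_k\to\beta$ does not give Theorem \ref{theo:1.2}, because it says nothing about divisors for which $\beta$ is positive but small. We therefore degenerate $X$ along the most destabilizing divisor at level $k$, as Blum-Liu-Zhou \cite{BLZ22} did for the unquantized threshold. A priori the limits are not even normal. The new point is that information at the single level $k$ forces them into a bounded family of $\Q$-Fano varieties independent of $k$ (Proposition \ref{prop:3.2}). It follows that they are K-semistable.

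(2) For Theorem \ref{theo:1.3} we solve the balancing equation to high order on all fibres $X_t$ at once, up to one real obstruction. The Chow weight gives the sign of the obstruction at $t=0$, and convexity of the K-energy gives the opposite sign for $t>0$. So the obstruction vanishes on a fibre at polynomial distance from $X_0$, where the method of \cite{Don01,PS04} still applies.

(3) The Fano example is built symmetrically from two del Pezzo threefolds of different degrees. The Futaki invariant does not see the degrees and vanishes, while the Chow weight does see them. A similar numerical symmetry underlies the toric example of \cite{OSY12}.

Finally, our results should be compared with the case of vector bundles, where balanced metrics detect Gieseker stability rather than slope stability \cite{Wan02}. Keller-Ross \cite{KR14} studied projectivizations of strictly Gieseker stable bundles and obtained Chow stability for suitable polarizations, along with examples that are not asymptotically Chow stable. Finite dimensional reductions near a cscK manifold appear in \cite{Sze10} and, for perturbed equations, in \cite{Der23}. We do not know whether Theorem \ref{theo:1.3} extends to singular $X_0$, nor the least dimension in Theorem \ref{theo:1.1}(1).

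\section{Valuative invariants and K-semistability}\label{sect:2}
Let $X$ be a Fano manifold. Fix a maximal compact subgroup of $\Aut_0(X)$. Let $T_c$ be the identity component of its center, $T\supset T_c$ a maximal torus in it, and $\T$ the complexification of $T$. Put $R_k:=H^0(X,-kK_X)$ and $N_k:=\dim R_k$. Let $\chi_1,\dots,\chi_{N_k}\in\mathfrak t^*$ be the weights of the canonical action on $R_k$, listed with multiplicity. The soliton vector field is the minimizer $\xi\in\mathfrak t_c$ of
\[
\mathcal F(\eta):=\lim_{k\to\infty}\frac1{N_k}\sum_i e^{\langle\chi_i,\eta\rangle/k}.
\]

\begin{proposition}[\cite{Tak15}, Theorem 1.1]\label{prop:2.1}
For large $k$ there is a unique $\xi_k\in\mathfrak t_c$ such that
\begin{equation}\label{eq:2.1}
\sum_i p_i\chi_i=0,\qquad\text{where}\quad p_i:=\frac{e^{\langle\chi_i,\xi_k\rangle/k}}{\sum_j e^{\langle\chi_j,\xi_k\rangle/k}}.
\end{equation}
Moreover $\xi_k\to\xi$.
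\end{proposition}
In particular $p_i\geq c/N_k$, with $c>0$ independent of $k$.

A $\Q$-Fano variety is a projective klt variety $Y$ with $-K_Y$ ample. If $\T$ acts on $Y$, we say that $Y$ \textbf{has the character of $X$} when $R_m(Y):=H^0(Y,-mK_Y)$ is isomorphic to $R_m$ as a $\T$-module for every $m$. Let $Y$ be such a variety. An \textbf{eigenbasis} is a basis $s=(s_i)$ of $R_k(Y)$ in which $s_i$ has weight $\chi_i$. We put
\[
D_s:=\frac1k\sum_i p_i\dv(s_i)\sim_\R-K_Y.
\]
An \textbf{invariant divisor} is a $\T$-invariant prime divisor $E$ over $Y$. We write $A(E)$ for its log discrepancy and set
\[
S_k(E):=\max_s\ord_E(D_s),\qquad \beta_k(E):=A(E)-S_k(E),\qquad \beta(E):=\lim_{k\to\infty}\beta_k(E).
\]
The maximum is attained by every eigenbasis compatible with the filtration defined by $\ord_E$. For the existence of the limit see \cite[Section 4.1]{BLXZ23}. Levels at which $kK_Y$ is not Cartier are compared with the others by multiplying by eigensections of bounded degree. We extend these invariants homogeneously to multiples of $\ord_E$.

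A nontrivial one-parameter subgroup $\eta$ of $\Aut(Y)$ defines a divisorial valuation $\wt_\eta$. If $s\in R_m(Y)$ has weight $\lambda$ for $\eta$, then
\begin{equation}\label{eq:2.2}
\wt_\eta(s)=\lambda+mA(\wt_\eta).
\end{equation}
We say that $E$ is of \textbf{product type} if $\ord_E$ is proportional to $\wt_\eta$ for some $\eta$ in $\T$. By \eqref{eq:2.1} and \eqref{eq:2.2}, such a divisor has $\beta_k=\beta=0$.

\begin{definition}[cf. \cite{HL23,BLXZ23}]\label{defi:2.1}
The pair $(Y,\xi)$ is K-semistable if $\beta(E)\geq0$ for every invariant divisor $E$.
\end{definition}

The weighted version of the Fujita-Odaka threshold \cite{FO18,RTZ21} is
\[
\delta_k(Y):=\inf_E\frac{A(E)}{S_k(E)}=\inf_s\lct(Y;D_s).
\]
Log canonical thresholds are constructible and lower semicontinuous in algebraic families. Hence the second infimum is attained. An equivariant log resolution then shows that the first is attained too.

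\begin{proposition}\label{prop:2.2}
\begin{enumerate}[{\rm (1)}]
\item If $(X,\xi)$ is K-semistable, then $\liminf\delta_k(X)\geq1$. If $(Y,\xi)$ is not K-semistable, then $\limsup\delta_k(Y)<1$.
\item Let $(Y_b)_{b\in B}$ be a $\Q$-Gorenstein family of $\Q$-Fano varieties over a smooth base, with a fibrewise $\T$-action, whose fibres have the character of $X$. Then the set of $b$ for which $(Y_b,\xi)$ is K-semistable is Zariski open.
\end{enumerate}
\end{proposition}
\begin{proof}
With $\xi$ in place of $\xi_k$, the first statement in (1) is the convergence of the weighted thresholds \cite[Section 4.1]{BLXZ23}, \cite[Section 6]{RTZ21}. Replacing $\xi$ by $\xi_k$ changes the $p_i$ by factors $1+o(1)$, uniformly in $i$. The second statement follows by fixing one divisor with $\beta<0$.

For (2), let $h(Y)$ be the infimum of the non-Archimedean $H$-functional. One has $h(Y)\leq\log\mathcal F(\xi)$, with equality if and only if $(Y,\xi)$ is K-semistable \cite{HL24}, \cite[Section 4]{BLXZ23}. The condition $h\geq h_0$ is open in families \cite[Theorem 1.4 and its proof]{BLXZ23}.
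\end{proof}

The next argument is that of Blum-Liu \cite{BL22}.

\begin{lemma}\label{lemm:2.1}
\begin{enumerate}[{\rm (1)}]
\item In a family as above for which the spaces $R_k(Y_b)$ form a vector bundle, the set $\{b:\delta_k(Y_b)\leq c\}$ is Zariski closed for every $c$.
\item If the action on $Y$ extends to a torus $\T'\supset\T$, then $\delta_k(Y)=\lct(Y;D_s)$ for some basis $s$ of $\T'$-eigenvectors.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the projective $B$-scheme which parametrizes a complete flag in each weight space of $R_k(Y_b)$. For a point $\mathfrak f$ of it, let $\ell(\mathfrak f)$ be the maximum of $\lct(Y_b;D_s)$ over eigenbases adapted to $\mathfrak f$. The map from eigenbases to flags is open, so $\ell$ is lower semicontinuous. Clearly $\ell(\mathfrak f)\geq\delta_k(Y_b)$. Equality holds if $\mathfrak f$ refines the filtration of a divisor computing $\delta_k(Y_b)$. Now (1) follows by properness. For (2), Borel's fixed point theorem gives a $\T'$-fixed point of the closed set $\{\ell=\delta_k(Y)\}$, and we take a basis of $\T'$-eigenvectors adapted to it.
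\end{proof}

Recall that $\alpha(Y)=\inf_F A(F)/\tau(F)$. Here $F$ runs over all prime divisors over $Y$, and $\tau(F)$ is the pseudoeffective threshold of $-K_Y$ along $F$.

\begin{lemma}\label{lemm:2.2}
For every $\alpha_0>0$ there is an integer $j\geq2$ with the following property. If $Y$ has the character of $X$, $\alpha(Y)\geq\alpha_0$, and $\delta_k(Y)>1-1/j$ for some $k\geq j$, then $(Y,\xi)$ is K-semistable.
\end{lemma}
\begin{proof}
The varieties with the character of $X$ and $\alpha\geq\alpha_0$ have the same volume, so they are bounded by Jiang's theorem \cite{Jia20}. Thus $-rK_Y$ is a very ample Cartier divisor for a fixed $r$, and each $Y$ is a $\T$-fixed point of one Hilbert scheme of $\PP(R_r^*)$. Stratify the closure of the set of these points. We obtain a family as in Proposition \ref{prop:2.2}(2), over a smooth base $B$ of finite type, which contains every $Y$. We may assume that the relative sheaves $\cO(-mK)$ for $0\leq m<r$ are flat and commute with base change. By Kawamata-Viehweg vanishing the spaces $R_m(Y_b)$ then form vector bundles for all $m$.

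By Lemma \ref{lemm:2.1}, the increasing sets
\[
B_j:=\{b:\delta_k(Y_b)\leq1-1/j\ \text{for all }k\geq j\}\qquad(j\gg0)
\]
are closed. By Proposition \ref{prop:2.2} their union is the K-unstable locus, which is also closed. A complex variety is not a countable union of proper closed subsets, so this locus equals some $B_j$.
\end{proof}

\section{The quantized setting}\label{sect:3}
Throughout this section $k$ is so large that $-kK_X$ is very ample and $\xi_k$ is defined.

\subsection{The quantized Ding functional}\label{sect:3.1}
Let $\mathcal H_k$ be the symmetric space of hermitian inner products on $R_k$. If $(s_i)$ is an $H$-orthonormal basis, then $(\sum|s_i|^2)^{-1/k}$ is a volume form on $X$. Let $\mu_H$ be the probability measure proportional to it. Note that $p_i$ depends only on the restriction of $\chi_i$ to $\mathfrak t_c$.

\begin{definition}[\cite{Tak15}, Definition 3.2]\label{defi:3.1}
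A metric $H\in\mathcal H_k^{T_c}$ is a quantized K\"ahler-Ricci soliton at level $k$ if, for an orthonormal basis of $T_c$-eigenvectors of weights $\chi_i|_{\mathfrak t_c}$,
\[
\int_X\frac{s_i\bar s_j}{\sum_l|s_l|^2}\,d\mu_H=p_i\delta_{ij}.
\]
\end{definition}

We have written the equation in scale invariant form. Its solutions are the critical points of the quantized Ding functional $\mathcal D^{(k)}$. Along the geodesic $H_\sigma$ with orthonormal bases $(e^{\sigma\lambda_i/2}s_i)$, this functional is
\begin{equation}\label{eq:3.1}
\mathcal D^{(k)}(H_\sigma)=-\log\int_X\Big(\sum_i e^{\sigma\lambda_i}|s_i|^2\Big)^{-1/k}-\frac\sigma k\sum_i p_i\lambda_i+{\rm const}.
\end{equation}
Put $\phi_\sigma=\frac1k\log\sum e^{\sigma\lambda_i}|s_i|^2$. Berndtsson's convexity \cite{Ber15} gives
\begin{equation}\label{eq:3.2}
\frac{d^2}{d\sigma^2}\mathcal D^{(k)}(H_\sigma)\geq\int_X\big(\ddot\phi_\sigma-|\bar\partial\dot\phi_\sigma|^2\big)\,d\mu_{H_\sigma}
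=\frac1k\int_X|V^\perp|^2\,d\mu_{H_\sigma}.
\end{equation}
Here $V$ is the vector field on $\PP(R_k^*)$ defined by ${\rm diag}(\lambda_i)$, and $V^\perp$ is its component normal to $X$.

The solitons thus form a closed convex $T$-invariant subset of $\mathcal H_k^{T_c}$. If it is nonempty it has a $T$-fixed point, by Cartan's theorem. Conversely, a critical point on $\mathcal H_k^T$ solves the equation. So we may work on $\mathcal H_k^T$.

When $\T$ is trivial, the following criterion is contained in \cite{RTZ21,Has21}.

\begin{proposition}\label{prop:3.1}
A quantized K\"ahler-Ricci soliton exists at level $k$ if and only if $\beta_k(E)>0$ for every invariant divisor $E$ which is not of product type.
\end{proposition}
\begin{proof}
Let $\mathfrak a\subset\R^{N_k}$ be the space of vectors of the form $\lambda_i=\langle\chi_i,\eta\rangle+c$, with $\eta\in\mathfrak t$ and $c\in\R$.

Assume the condition on $\beta_k$. The directions in $\mathfrak a$ lie in the Euclidean factor of $\mathcal H_k^T$, so $\mathcal H_k^T$ is a Riemannian product $\mathfrak a\times\mathcal H'$. The functional is constant along $\mathfrak a$, by \eqref{eq:2.1} and the invariance of integrals under automorphisms. By convexity it has a minimum provided that \eqref{eq:3.1} has positive slope at infinity for every eigenbasis $s$ and every $\lambda\notin\mathfrak a$.

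Take an equivariant log resolution of $\sum\dv(s_i)$. Let $P$ be the polytope of probability vectors $q$ such that $(X,\frac1k\sum q_i\dv(s_i))$ is log canonical. It is cut out of the simplex by the inequalities $\sum q_i\ord_F(s_i)\leq kA(F)$, for finitely many invariant divisors $F$. Since $\beta_k\geq0$, we have $p\in P$. If the inequality for $F$ is an equality at $p$, then $\beta_k(F)\leq0$. So $F$ is of product type, and $(\ord_F(s_i))_i\in\mathfrak a$ by \eqref{eq:2.2}. As all $p_i$ are positive, the normal cone of $P$ at $p$ is contained in $\mathfrak a$. Hence there is $q\in P$ with $\langle q-p,\lambda\rangle>0$.

For $0<\epsilon<1$ we have
\[
\sum_i e^{\sigma\lambda_i}|s_i|^2\geq\prod_i\big(e^{\sigma\lambda_i}|s_i|^2\big)^{(1-\epsilon)q_i}\cdot\Big(e^{\sigma\min\lambda}\sum_i|s_i|^2\Big)^{\epsilon},
\]
and $(X,\frac{1-\epsilon}k\sum q_i\dv(s_i))$ is klt. The slope is therefore at least
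\[
\frac1k\big((1-\epsilon)\langle q,\lambda\rangle+\epsilon\min\lambda-\langle p,\lambda\rangle\big),
\]
which is positive for small $\epsilon$.

Conversely, let $H\in\mathcal H_k^T$ be a soliton and $E$ an invariant divisor with $\beta_k(E)\leq0$. Choose an orthonormal eigenbasis compatible with $E$, and put $\lambda_i=\ord_E(s_i)$. Near a general point of $E=\{z_1=0\}$ on a smooth model, integrate over $|z_1|^2\leq e^{-\sigma}$. This shows that the integral in \eqref{eq:3.1} is at least $ce^{-\sigma A(E)}$. Hence
\[
\mathcal D^{(k)}(H_\sigma)\leq\sigma\beta_k(E)+C.
\]
Since $H$ is a minimum, $\beta_k(E)=0$ and the convex function $\mathcal D^{(k)}(H_\sigma)$ is constant. By \eqref{eq:3.2}, the one-parameter subgroup with weights $\lambda_i$ preserves $X$. It commutes with the maximal torus $\T$, so it induces a one-parameter subgroup $\eta$ of $\T$. The numbers $\lambda_i$ and $\wt_\eta(s_i)$ differ by a constant, and both have minimum zero. They are therefore equal, and $A(E)=S_k(E)=S_k(\wt_\eta)=A(\wt_\eta)$.

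The center of $E$ lies in the smooth fixed component $Z=\{s_i=0\text{ whenever }\lambda_i>0\}$. Near a point of that center, choose a nonvanishing $s_l$, and choose part of a coordinate system cutting out $Z$ among the ratios $s_i/s_l$ with $\lambda_i>0$. The valuation $\wt_\eta$ is monomial in these coordinates, and $\ord_E$ has the same values on them and the same log discrepancy. Thus $E$ is an lc place of their normal crossing divisor, so it is monomial too, and $\ord_E=\wt_\eta$.
\end{proof}

\subsection{Boundedness from a single level}\label{sect:3.2}
For a semi-log canonical (slc) variety, log discrepancies are computed on the normalization with its conductor. The space $R_m(Y)$ consists of the sections of the reflexive sheaf $\cO_Y(-mK_Y)$.

\begin{proposition}\label{prop:3.2}
Given $n$ and $a>0$, there is $m_0$ with the following property. Let $Y$ be an integral projective slc variety of dimension $n$ with $-K_Y$ ample. Suppose that for one integer $m\geq m_0$ we have $\dim R_m(Y)\geq am^n$, and that $(Y,\frac am\dv(s))$ is slc for every nonzero $s\in R_m(Y)$. Then $Y$ is a $\Q$-Fano variety and $\alpha(Y)\geq a/4$.
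\end{proposition}
\begin{proof}
\emph{Step 1. The Seshadri constant of $-K_Y$ at a general point is bounded below in terms of $n$ and $a$.} We differentiate at a general point, in the spirit of \cite{EKL95}. On a smooth open set choose \'etale coordinates and a trivialization of $K_Y$. A basis of $R_m(Y)$ becomes a vector $\mathbf s$ of functions. Order $\mathbb N^n$ by degree and then lexicographically. Let $\Gamma$ be the set of $\gamma$ for which $\partial^\gamma\mathbf s$ is not a $\C(Y)$-linear combination of earlier derivatives. Differentiating a linear relation shows that the complement of $\Gamma$ is stable under adding elements of $\mathbb N^n$. So $\Gamma$ contains, with each $\gamma$, every exponent which is coordinatewise smaller.

At a general point $x$, the set $\Gamma$ consists of the lowest exponents of the Taylor series of the nonzero sections. Hence $\#\Gamma\geq am^n$. Log canonicity gives ${\rm mult}_x(s)\leq nm/a$, so $\Gamma\subset[0,nm/a]^n$. At most $n(cm+1)(nm/a+1)^{n-1}$ lattice points of this cube have a coordinate less than $cm$. This number is less than $am^n$ if $c=c(n,a)>0$ is small and $m$ is large. Therefore $\Gamma$ contains all exponents of degree at most $cm$, that is, $R_m(Y)$ separates $\lfloor cm\rfloor$-jets at $x$.

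Given an irreducible curve through $x$, take a section of multiplicity $\lfloor cm\rfloor$ whose leading form does not vanish on the tangent cone of the curve. Intersecting its divisor with the curve shows that the Seshadri constant is at least $\lfloor cm\rfloor/m\geq c/2$. We take $m_0>\max(a,6n/c)$.

\emph{Step 2. Sections with large vanishing.} Let $F$ be any prime divisor on a resolution $\pi\colon Z\to Y$. Fix a rational $n$-form $\Omega$. It determines a divisor $K_Z$ and a nef and big $\Q$-divisor $L=-\pi^*K_Y$, with
\[
K_Z+L=\sum_P(A(P)-1)P,
\]
where $P$ runs over the prime divisors on $Z$. Choose a rational number $t$ with $\frac12m\tau(F)\leq t<\frac23m\tau(F)$, and an effective $\Q$-divisor $G\sim_\Q\frac{2m}3L-tF$. Write
\[
M:=\lceil(m+1)L-tF\rceil=(m+1)L-tF+B,
\]
so that the coefficients of $B$ lie in $[0,1)$.

Take a general point $x$ outside the supports of $B$ and $G$. By Step 1, the Seshadri constant of $-\frac m3K_Y$ at $x$ exceeds $n$. Hence there is an effective $G_x\sim_\Q\frac m3L$ which is not klt at $x$ but is klt in a punctured neighbourhood of $x$. Now $M-(B+G+G_x)\sim_\Q L$, and $x$ is an isolated point of the non-klt locus of $B+G+G_x$. Nadel vanishing gives a section of $K_Z+M$ which does not vanish at $x$. View it as a rational function $f$, and put $s=f\,\Omega^{-m}$. Then
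\begin{equation}\label{eq:3.3}
\ord_P(s)>-A(P)\quad\text{for all }P,\qquad \ord_F(s)>t-A(F).
\end{equation}

At a smooth codimension one point of $Y$, the order of $s$ is an integer greater than $-1$, so $s$ is regular there. At a node $K_Y$ is Cartier and the branches have $A=0$. So $s$ vanishes on the branches and is again regular. By the $S_2$ property, $s\in R_m(Y)$. The hypothesis and \eqref{eq:3.3} now give
\[
A(F)\geq\frac am\ord_F(s)>\frac a2\tau(F)-\frac amA(F).
\]
Thus $A(F)>a\tau(F)/4>0$ for every $F$. In particular the conductor is zero, so $Y$ is normal and klt, and $\alpha(Y)\geq a/4$.
\end{proof}

\subsection{The most destabilizing divisor at level $k$}\label{sect:3.3}
\begin{lemma}\label{lemm:3.1}
Suppose that $\delta:=\delta_k(X)\leq1$ and that the invariant divisor $E$ computes it. Then $Y:={\rm Proj}\bigoplus_m\gr_ER_m$ is an integral slc variety with $-K_Y$ ample, on which $\T':=\T\times\C^*$ acts. For all $m$ we have $R_m(Y)=\gr_ER_m$, and $\C^*$ has weight $\lambda-mA(E)$ on the graded piece of order $\lambda$. Moreover $(Y,\delta D_{\bar s})$ is slc for every basis $\bar s$ of $R_k(Y)$ consisting of $\T'$-eigenvectors.
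\end{lemma}
\begin{proof}
Let $s$ be any eigenbasis of $R_k$ compatible with $E$. Then $(X,\delta D_s)$ is log canonical and $E$ is an lc place. The same holds for $\Delta:=\delta D_s+\frac{1-\delta}kG\sim_\R-K_X$, where $G\in|-kK_X|$ is general. These conditions on the coefficients of $\Delta$ define a rational polytope, so $E$ is also an lc place of a $\Q$-complement. By \cite[Theorem A.2]{BLX22}, the filtration $\mathcal F_E$ is finitely generated. It defines a test configuration $\mathcal Y\to\C$ with integral central fibre $Y$, such that $(\mathcal Y,Y)$ is log canonical and $-K_{\mathcal Y}$ is ample. We have
\[
H^0(\mathcal Y,-mK_{\mathcal Y/\C})=\bigoplus_{\lambda\in\mathbb Z}t^{mA(E)-\lambda}\mathcal F_E^\lambda R_m .
\]

The variety $\mathcal Y$ is klt, because it is smooth outside the Cartier divisor $Y$. So $\cO(-mK_{\mathcal Y})$ is Cohen-Macaulay \cite[Corollary 5.25]{KM98}, and $Y$ is slc by adjunction. The restriction of this sheaf to $Y$ is $S_2$ and agrees with $\cO_Y(-mK_Y)$ in codimension one, hence everywhere. Kawamata-Viehweg vanishing on $\mathcal Y$ now gives the description of $R_m(Y)$.

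Given $\bar s$, lift it to a compatible eigenbasis $s$ of $R_k$, and form $\Delta$ as above. The valuation $\ord_Y$ is the monomial combination of $E\times\C$ and $X\times0$ with weights $(1,1)$. It is therefore an lc place of the log canonical pair $(X\times\C,X\times0+\Delta\times\C)$, whose log canonical class is $\R$-trivial. Hence $(\mathcal Y,Y+\overline\Delta)$ is crepant to this pair, where $\overline\Delta$ is the closure of $\Delta\times\C^*$, and is log canonical. The closure of $\dv(s_i)\times\C^*$ restricts to $\dv(\bar s_i)$ on $Y$. The last assertion follows by adjunction.
\end{proof}

\begin{proposition}\label{prop:3.3}
Suppose that $(X,\xi)$ is K-semistable and that $k$ is large. If $\delta_k(X)\leq1$, then every invariant divisor $E$ computing $\delta_k(X)$ satisfies $\beta(E)=0$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:2.2} we may assume $\delta:=\delta_k(X)\geq1/2$. Let $Y$ be as in Lemma \ref{lemm:3.1}, and put $m=\lfloor k/2\rfloor$. For a $\T'$-eigenvector $u\in R_m(Y)$, extend a basis of $\T'$-eigenvectors of $u\cdot R_{k-m}(Y)$ to such a basis $\bar s$ of $R_k(Y)$. Since $p_i\geq c/N_k$,
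\[
\delta D_{\bar s}\geq\frac{cN_{k-m}}{2kN_k}\dv(u)\geq\frac am\dv(u),
\]
where $a>0$ depends only on $X$. So $(Y,\frac am\dv(u))$ is slc. The sections for which this fails form a closed $\T'$-invariant subset of $\PP(R_m(Y))$. It has no fixed point, hence is empty. After decreasing $a$ we also have $N_m\geq am^n$.

By Proposition \ref{prop:3.2}, for large $k$ the variety $Y$ is $\Q$-Fano with $\alpha(Y)\geq a/4$. It has the character of $X$. Lemmas \ref{lemm:2.1}(2) and \ref{lemm:3.1} give $\delta_k(Y)\geq\delta_k(X)$. Let $j$ be the integer of Lemma \ref{lemm:2.2} for $\alpha_0=a/4$; it does not depend on $k$ or $E$. For large $k$ we have $k\geq j$ and $\delta_k(X)>1-1/j$, so $(Y,\xi)$ is K-semistable.

Let $\zeta$ be the one-parameter subgroup $\C^*\subset\T'$, which acts nontrivially on $Y$. Its weights are given in Lemma \ref{lemm:3.1}, and \eqref{eq:2.2} yields $\beta(\wt_{\pm\zeta})=\pm\beta(E)$. Both numbers are nonnegative, so $\beta(E)=0$.
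\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:1.2}]
If $(X,\xi)$ is not K-semistable, then one fixed divisor has $\beta_k<0$ for all large $k$. By Proposition \ref{prop:3.1} both (a) and (b) fail. So assume that $(X,\xi)$ is K-semistable. Then (a) implies (b) by Proposition \ref{prop:3.1}.

Suppose that (a) fails. By the same proposition, some invariant divisor $E$ which is not of product type has $\beta_k(E)\leq0$. Thus $\delta_k(X)\leq1$. If $\delta_k(X)=1$, then $E$ computes it. If $\delta_k(X)<1$, replace $E$ by a divisor computing it; this divisor has $\beta_k<0$, so it is not of product type either. In both cases Proposition \ref{prop:3.3} gives $\beta(E)=0$. Hence (b) fails.
\end{proof}

\section{Asymptotic Chow stability near a cscK manifold}\label{sect:4}
We work under the hypotheses of Theorem \ref{theo:1.3}. Write $g_\tau\colon X_t\to X_{\tau t}$ for the action. A section $s$ of $kL_0$ has weight $\lambda$ if $(g_\tau)_*s=\tau^\lambda s$.

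The Donaldson-Futaki invariant of $\mathcal X$ is the Futaki invariant of the cscK manifold $X_0$, so it vanishes. As $X_0\not\cong X$, Stoppa's theorem \cite{Sto09} shows that $c_1(L)$ contains no cscK metric. For large $k$, the number $\Chow_k$ is a positive multiple of a Hilbert-Mumford weight of the Chow point of $(X,kL)$ \cite{RT07}. Its positivity is therefore necessary for stability. We assume from now on that $\Chow_k>0$ for large $k$.

\subsection{Approximate solutions}\label{sect:4.1}
For a positively curved metric $e^{-\phi}$ on $L_t$, put $\omega_\phi=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\phi$ and $dV_\phi=\omega_\phi^n/n!$. Let $\rho_k(\phi)=\sum|s_i|^2e^{-k\phi}$ be the Bergman function of the inner product $\int|s|^2e^{-k\phi}dV_\phi$. We normalize the scalar curvature so that
\begin{equation}\label{eq:4.1}
k^{-n}\rho_k(\phi)\sim1+\Scal(\phi)k^{-1}+\cdots.
\end{equation}
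This expansion holds in every $C^r$ norm, uniformly in compact smooth families of complex structures and metrics, and its coefficients depend smoothly on these data \cite[Theorem 1.1]{DLM06}.

Let $\phi_0$ be a metric on $L_0$ with curvature $\omega_0$. It is $S^1$-invariant, by the Matsushima-Lichnerowicz theorem. For any invariant metric $\phi$ on $L_0$ define the Hamiltonian
\[
\Theta_\phi:=\frac d{d\sigma}\Big|_{\sigma=0}g_{e^{-\sigma/2}}^*\phi.
\]
Along this path the squared $L^2$ norm of a section of weight $\lambda$ is multiplied by $e^{-\sigma\lambda}$. Differentiating the logarithm of the determinant of the inner product gives
\begin{equation}\label{eq:4.2}
w_k=\int_{X_0}(k\Theta_\phi-\Delta_\phi\Theta_\phi)\rho_k(\phi)\,dV_\phi ,
\end{equation}
where $\Delta_\phi$ is the linearization of $\log dV_\phi$. In particular $\Theta_\phi$ has mean $F_0$. Put $\theta:=\Theta_{\phi_0}-F_0$, which is not zero. We fix a smooth trivialization of the family over $[0,1]$ and use it to regard $\theta$ as a function on each $X_t$.

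\begin{lemma}\label{lemm:4.1}
There are $t_1>0$ and a smooth family of positively curved metrics $\phi_t$ on $L_t$, for $0\leq t\leq t_1$, such that
\[
\Scal(\phi_t)=a_0(t)+b_0(t)\theta,\qquad b_0(0)=0.
\]
Moreover, there are functions $u_j(t)$ and real numbers $a_j(t),b_j(t)$, for $j\geq1$, smooth in $t\in[0,t_1]$, with the following property. For fixed $q$ put
\[
\phi_{t,k}=\phi_t+\sum_{j=1}^qk^{-j}u_j(t),\quad a(t,k)=\sum_{j=0}^qk^{-j}a_j(t),\quad b(t,k)=\sum_{j=0}^qk^{-j}b_j(t).
\]
Then $\phi_{0,k}$ is $S^1$-invariant and, uniformly in $t$ and in every $C^r$ norm,
\begin{equation}\label{eq:4.3}
k^{-n}\rho_k(\phi_{t,k})=1+k^{-1}\big(a(t,k)+b(t,k)\theta\big)+O(k^{-q-2}).
\end{equation}
\end{lemma}
\begin{proof}
The linearization of $\Scal$ at $\phi_0$ is a multiple of the Lichnerowicz operator. It is self-adjoint and elliptic, with kernel spanned by $1$ and $\theta$. Hence
\[
(u,a,b)\mapsto D\Scal_{\phi_0}(u)-a-b\theta
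\]
is an isomorphism of H\"older spaces when $u$ is restricted to the orthogonal complement of that kernel. The implicit function theorem and elliptic regularity give $\phi_t$. The corresponding operator at $\phi_t$ remains invertible if $t_1$ is small.

Substitute $\phi_{t,k}$ in \eqref{eq:4.1}. For $1\leq j\leq q$, the coefficient of $k^{-j-1}$ is $D\Scal_{\phi_t}(u_j)$ plus an expression in $\phi_t,u_1,\dots,u_{j-1}$. So we can solve for $(u_j,a_j,b_j)$ inductively and uniquely. Uniqueness gives the invariance at $t=0$.
\end{proof}

\begin{lemma}\label{lemm:4.2}
If $t_1$ is small enough, then $b_0>0$ on $(0,t_1]$.
\end{lemma}
\begin{proof}
Since $c_1(L)$ has no cscK metric, $b_0$ does not vanish on $(0,t_1]$. Suppose that it is negative. Consider the path of metrics $\psi_\sigma=g_t^*\phi_t$ on $L$, where $t=e^{-\sigma/2}$. We have $\dot\psi_\sigma=g_t^*\Theta_t$, where $\Theta_t$ is the derivative of the family $(\phi_t)$ along the generator of the flow $g_{e^{-\sigma/2}}$. It is smooth up to $t=0$, and $\Theta_0=\theta+F_0$. So the K-energy $\mathcal M$ satisfies
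\[
\frac d{d\sigma}\mathcal M(\psi_\sigma)=-\int_{X_t}\Theta_t\big(\Scal(\phi_t)-\overline{\Scal}\big)dV_{\phi_t}=-b_0(t)\big(\|\theta\|^2+O(t)\big).
\]
Thus $\mathcal M(\psi_\sigma)$ is strictly increasing for $\sigma\geq\sigma_0$, with $\sigma_0$ large.

On the other hand, Chen's inequality \cite{Che09} states that
\[
\mathcal M(\psi_\sigma)-\mathcal M(\psi_{\sigma_0})\leq d(\psi_{\sigma_0},\psi_\sigma)\,\|\Scal(\psi_\sigma)-\overline{\Scal}\|_{L^2},
\]
where $d$ is the Mabuchi distance. The distance is $O(\sigma)$ because $\Theta_t$ is bounded. The last factor is $O(e^{-\sigma/2})$ because $b_0(0)=0$. The right side therefore tends to zero, a contradiction.
\end{proof}

\begin{lemma}\label{lemm:4.3}
Fix $q\geq n$. There is $c>0$ such that, for all large $k$, the function $b(\cdot,k)$ has a zero $t^{(k)}\in[ck^{-n},t_1]$. Moreover $t^{(k)}\to0$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:4.2} to $\phi_{0,k}$. The function $\theta_k:=\Theta_{\phi_{0,k}}-F_0=\theta+O(k^{-1})$ has mean zero, so \eqref{eq:4.3} gives
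\begin{align*}
-kN_k\Chow_k&=\int_{X_0}(k\theta_k-\Delta\theta_k)\rho_k(\phi_{0,k})\,dV_{\phi_{0,k}}\\
&=k^n\Big(b(0,k)\big(\|\theta\|^2+O(k^{-1})\big)+O(k^{-q-1})\Big).
\end{align*}
For large $k$, the quantity $kN_k\Chow_k$ is a polynomial with positive values. So it is bounded below by a positive constant, and $b(0,k)\leq-c'k^{-n}$.

As $k\to\infty$ we have $b(\cdot,k)\to b_0$ in $C^1[0,t_1]$. By Lemma \ref{lemm:4.2} and the intermediate value theorem there is a zero, and every zero tends to $0$. The uniform bound on $\partial_tb$ gives the lower bound.
\end{proof}

\subsection{Perturbation to a balanced embedding}\label{sect:4.2}
We follow Donaldson \cite{Don01} and Phong-Sturm \cite{PS04}. Their key estimate degenerates as $t\to0$, since $X_0$ has a holomorphic vector field. The next lemma shows that the loss is only polynomial.

\begin{lemma}\label{lemm:4.4}
There are $C,\kappa>0$ such that every smooth $(1,0)$-vector field $W$ on $(X_t,\omega_{\phi_t})$, for $0<t\leq t_1$, satisfies $\|W\|^2_{L^2}\leq Ct^{-\kappa}\|\bar\partial W\|^2_{L^2}$.
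\end{lemma}
\begin{proof}
Such an inequality holds for a fixed metric on $X$, because $H^0(X,T_X)=0$. The biholomorphism $g_t\colon X\to X_t$ is the time $|\log t|$ flow of a smooth vector field on the compact set $\mathcal X|_{[0,1]}$. By Gronwall's inequality, its differential and that of its inverse are bounded by a constant times a fixed power of $t^{-1}$. Transport the inequality by $g_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:1.3}]
The exponent $\kappa$ does not depend on $q$. Fix $q>n+2+n\kappa$. Put $t=t^{(k)}$, $\phi=\phi_{t,k}$ and $N=N_k$. Embed $X_t\cong X$ in $\PP^{N-1}$ by an $L^2$-orthonormal basis. By \eqref{eq:4.3}, $\rho_k(\phi)$ is a constant times $1+O(k^{-q})$. Hence the induced metric satisfies $k^{-1}\omega_{FS}=\omega_\phi+O(k^{-q})$ in $C^2$. Let $\nu$ denote the Fubini-Study volume measure, normalized to have mass one. The matrix
\[
M_{ij}:=N\int_{X_t}\frac{z_i\bar z_j}{|z|^2}\,d\nu=\int_{X_t}s_i\bar s_je^{-k\phi}\big(1+O(k^{-q})\big)dV_\phi
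\]
satisfies $\|M-I\|_{\rm op}\leq Ck^{-q}$.

Let $\Lambda$ be a traceless hermitian matrix with $\tr\Lambda^2=1$. Let $h=\langle\Lambda z,z\rangle/|z|^2$ be its Hamiltonian and $V$ its holomorphic vector field. We normalize lengths so that $|V|^2+h^2=|\Lambda z|^2/|z|^2$. Write $V=V^\top+V^\perp$ for the tangential and normal parts. The function
\[
f(\sigma):=\int_{e^{\sigma\Lambda}X_t}h\,d\nu
\]
is a positive multiple of the derivative of the logarithm of the Chow norm, and
\[
f'(\sigma)=2\int_{e^{\sigma\Lambda}X_t}|V^\perp|^2\,d\nu;
\]
see \cite{Zha96,PS04}. If $f(1)>0$ for every $\Lambda$, then the Chow norm is proper on $SL(N,\C)$, and the Chow point is stable. We have
\begin{equation}\label{eq:4.4}
|f(0)|=N^{-1}|\tr\Lambda(M-I)|\leq Ck^{-q}N^{-1/2}.
\end{equation}

We now bound $f'(0)$ from below, taking norms with respect to $\omega_{FS}$ and $\nu$. The scalar curvature of $\omega_{FS}|_{X_t}$ is bounded. By the Gauss equation, so is the second fundamental form of $X_t$. Since $V$ is holomorphic, $\bar\partial V^\top$ is, up to sign, the adjoint of the second fundamental form applied to $V^\perp$. Lemmas \ref{lemm:4.3} and \ref{lemm:4.4}, after rescaling the metric by $k$, give
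\[
\|V^\top\|^2\leq Ck^{1+n\kappa}\|V^\perp\|^2.
\]
The field $V^\top$ is a fixed multiple of the gradient of $h|_{X_t}$. The Poincar\'e inequality for functions is uniform in $t$, so $\|h\|^2\leq f(0)^2+Ck\|V^\top\|^2$. Therefore
\[
\frac1{2N}\leq\frac{\tr(\Lambda^2M)}N=\|h\|^2+\|V^\top\|^2+\|V^\perp\|^2\leq f(0)^2+Ck^{2+n\kappa}\|V^\perp\|^2.
\]
Together with \eqref{eq:4.4} and $N=O(k^n)$, this gives $f'(0)\geq ck^{-n-2-n\kappa}$.

The map $e^{\sigma\Lambda}$ preserves $V$. Since $\|\Lambda\|_{\rm op}\leq1$, it distorts the Fubini-Study metric by a factor at most $e^{4\sigma}$. The number $|V^\perp|$ is the quotient norm of $V$ in the normal bundle. Hence $f'(\sigma)\geq c_nf'(0)$ for $0\leq\sigma\leq1$, and on this interval
\[
f(\sigma)\geq c\,\sigma k^{-n-2-n\kappa}-Ck^{-q}.
\]
By the choice of $q$, there are numbers $\sigma_k\to0$, independent of $\Lambda$, with $f(\sigma)>0$ for $\sigma\geq\sigma_k$. So $(X,kL)$ is Chow stable for all large $k$.

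The balanced embedding minimizes the Chow norm, so it is $e^{\sigma\Lambda}X_t$ for some $\Lambda$ and some $\sigma\leq\sigma_k$. Its metric $k^{-1}\omega_{FS}$ is therefore $(1+o(1))$-bi-Lipschitz to $\omega_\phi$. Since $t^{(k)}\to0$, it converges to $(X_0,\omega_0)$.
\end{proof}

\section{The examples}\label{sect:5}
\subsection{A polarized surface}\label{sect:5.1}
Let $C$ be a curve of genus two, with distinct points $c_1,\dots,c_4$ and a line bundle $\mathcal N$ of degree $9$. Let $X_t$ be the blow-up of $C\times\PP^1$ at
\[
(c_1,0),\quad(c_2,0),\quad(c_3,\infty),\quad(c_4,1/t),
\]
with exceptional curves $E_1,\dots,E_4$. Put
\[
L_t=\mathcal N\boxtimes\cO(5)-2E_1-2E_2-3E_3-E_4.
\]
These surfaces form a smooth family over $\C$ with the action $(c,z,t)\mapsto(c,\tau^{-1}z,\tau t)$. The function $z$ has weight one.

\begin{proposition}\label{prop:5.1}
This family satisfies the hypotheses of Theorem \ref{theo:1.3}, and $\Chow_k=\dfrac1{72(36k^2-1)}$.
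\end{proposition}
\begin{proof}
Every curve in $X_0$ degenerates to a sum of invariant curves. These are the components of fibres and the two fixed sections, and $L_0$ has positive degree on each of them. As $L_0^2=72$, the bundle $L_0$ is ample, and hence so is every $L_t$. Vector fields on $X_t$ are the vector fields on $\PP^1$ vanishing at $0$, $\infty$ and $1/t$. They are zero for $t\neq0$, and are spanned by $z\partial_z$ for $t=0$.

For $0\leq j\leq5k$, the weight $j$ part of $H^0(X_0,kL_0)$ is
\[
H^0\big(C,\ k\mathcal N-(2k-j)_+(c_1+c_2)-(j-2k)_+c_3-(j-4k)_+c_4\big).
\]
These line bundles have degree at least $5k$, so the dimension is the degree minus one. Summing over $j$ gives
\[
N_k=36k^2-1,\qquad w_k=\frac{5k}2N_k-\frac{k^3}2.
\]
This proves the formula for $\Chow_k$. It also shows that $K_{X_0}\cdot L_0=0$, and that the Futaki invariant vanishes, since $\Chow_k=O(k^{-2})$.

Finally we use a theorem of LeBrun-Singer \cite[Section 3.2]{LS93}. On a blown-up ruled surface of genus at least two whose vector fields are spanned by the generator of a $\C^*$-action, every K\"ahler class with zero total scalar curvature and zero Futaki invariant contains a scalar-flat K\"ahler metric. This applies to $c_1(L_0)$.
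\end{proof}

\subsection{A Fano manifold}\label{sect:5.2}
Let $u,v,x,y$ each denote four variables, indexed by $0,\dots,3$. Take general quadratic forms $Q_1(u),Q_2(u)$ and a general quartic form $G(v)$. Put
\[
B_1=\{u_4^2=Q_1(u),\ u_5^2=Q_2(u)\}\subset\PP^5,\qquad B_2=\{v_4^2=G(v)\}\subset\PP(1,1,1,1,2).
\]
These are smooth threefolds with $-K_{B_i}=\cO(2)$, of degrees $4$ and $2$. They are finite over $\PP^3_u$ and $\PP^3_v$ respectively, and they have finite automorphism groups \cite{KPS18}. Define
\[
X_t=\{x\cdot u+t\,y_0u_4=0,\ \ y\cdot v=0\}\subset\PP^7_{x,y}\times B_1\times B_2.
\]
The two linear forms in $(x,y)$ are independent at every point of $B:=B_1\times B_2$. So $X_t$ is a $\PP^5$-bundle over $B$ and has dimension $11$. By adjunction $L_t:=-K_{X_t}=\cO(6,1,1)$, which is ample. The action $(y,t)\mapsto(\tau^{-1}y,\tau t)$ makes this family a smooth test configuration. The $y_j$ have weight one, and the other coordinates have weight zero.

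\begin{lemma}\label{lemm:5.1}
We have $H^0(X_1,T_{X_1})=0$, and $H^0(X_0,T_{X_0})$ is spanned by the generator of the action.
\end{lemma}
\begin{proof}
Let $\mathcal E_t$ be the kernel of the map $\cO_B^8\to\cO(1,0)\oplus\cO(0,1)$ given by the two linear forms $\ell_1(b_1)$ and $\ell_2(b_2)$. Since $B$ has no vector fields, $H^0(X_t,T_{X_t})={\rm End}(\mathcal E_t)/\C$. The bundles $\cO(-1,0)$ and $\cO(0,-1)$ have no $H^0$ and no $H^1$. Hence $H^0(\mathcal E_t^*)$ is the space $U$ of linear forms in $x,y$. So the endomorphisms of $\mathcal E_t$ correspond to the linear maps of $U$ which preserve all the planes $\langle\ell_1(b_1),\ell_2(b_2)\rangle$.

Intersect these planes as $b_2$ varies, and then as $b_1$ varies. This shows that every $\ell_i(b_i)$ is an eigenvector. By connectedness, the condition is that the map be scalar on the span $U_i$ of the $\ell_i(b_i)$, for $i=1,2$. We have $U_2=\langle y\rangle$. If $t=0$, then $U_1=\langle x\rangle$ and the two scalars are independent. If $t\neq0$, then $U_1=\langle x,y_0\rangle$ meets $U_2$ and the scalars are equal.
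\end{proof}

\begin{lemma}\label{lemm:5.2}
For $k\geq1$ we have $\displaystyle\Chow_k=\binom{6k+6}7\frac{(k+1)(2k+1)}{6N_k}>0$.
\end{lemma}
\begin{proof}
A del Pezzo threefold of degree $d$ has Hilbert polynomial
\[
P_d(k)=(k+1)\Big(1+\frac{dk(k+2)}6\Big).
\]
The Koszul complex of the two equations resolves $H^0(X_0,kL_0)$, since its terms have no higher cohomology. Grade it by the degree in $y$ minus the degree in $x$. By symmetry, the sum of the degrees on each space $H^0(\PP^7\times B,\cO(a,b,c))$ is zero. The two equations have degrees $-1$ and $+1$. The sum of the degrees on $H^0(X_0,kL_0)$ is therefore
\begin{align*}
2w_k-6kN_k&=\binom{6k+6}7\big(P_4(k-1)P_2(k)-P_4(k)P_2(k-1)\big)\\
&=-\binom{6k+6}7\frac{k(k+1)(2k+1)}3.
\end{align*}
Since $N_k$ has degree $11$, we get $F_0=3$ and the stated formula.
\end{proof}

It remains to find a K\"ahler-Einstein metric on $X_0$. Put
\[
W=\{x\cdot u=0,\ y\cdot v=0\}\subset\PP^7\times\PP^3\times\PP^3,\qquad\Delta=\tfrac12\dv(Q_1Q_2G).
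\]
The map $X_0\to W$ is a Galois cover, and $K_{X_0}$ is the pull-back of $K_W+\Delta=\cO(-6,-1,-1)$. Below, K-stability of log Fano pairs has its usual unweighted meaning \cite{Xu25}. We write $\beta_\Delta=A_{W,\Delta}-S$, where $S$ is the expected vanishing order of $\cO(6,1,1)$. We first treat the special boundary
\[
\Delta_0=\tfrac12\dv(u_0u_1u_2u_3v_0v_1v_2v_3)
\]
by passing to a torus quotient, an idea due to S\"u\ss\ \cite{Sus13}.

\begin{lemma}\label{lemm:5.3}
The pair $(W,\Delta_0)$ is K-polystable.
\end{lemma}
\begin{proof}
Consider the torus which rescales the coordinates and fixes the products $z_j=x_ju_j$ and $z_j'=y_jv_j$. Let $\Sigma$ be the reductive group generated by this torus, the permutations of the pairs $(x_j,u_j)$, and the exchange of $(x,u)$ with $(y,v)$. By Zhuang's criterion \cite[Corollary 4.14]{Zhu21}, it suffices to show that $\beta_{\Delta_0}(E)>0$ for every $\Sigma$-invariant prime divisor $E$ over $W$.

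If one coordinate vanished on the center of $E$, then by symmetry so would all the coordinates of the same projective space. Hence the center meets the open set $W^\circ$ where no coordinate vanishes. The map $([x:y],[z],[z'])$ identifies $W^\circ$ with the product of $(\C^*)^7$ and an open subset of
\[
\textstyle\{\sum z_j=0\}\times\{\sum z'_j=0\}=\PP^2\times\PP^2.
\]

Sections of $\cO_W(6k,k,k)$ are restrictions of polynomials. On $W^\circ$, a torus eigensection is thus a Laurent monomial in $x,y$ times a form $f(z,z')$ of bidegree $(k,k)$. The pair $(\PP^2\times\PP^2,\frac1k\dv f)$ is log canonical, as one sees by degenerating $f$ to a monomial. So every eigensection vanishes along $E$ to order at most $kA_W(E)=kA_{W,\Delta_0}(E)$. The filtration by $\ord_E$ is torus invariant, so the same holds for every nonzero section. The expected vanishing order is strictly smaller than the maximal one, and hence $\beta_{\Delta_0}(E)>0$.
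\end{proof}

\begin{proposition}\label{prop:5.2}
For general $Q_1,Q_2,G$, the manifold $X_0$ is K\"ahler-Einstein.
\end{proposition}
\begin{proof}
The variety $W$ is the projectivization of the direct sum of the two pull-backs of $\Omega_{\PP^3}(1)$ to $\PP^3\times\PP^3$. The bundle $\Omega_{\PP^3}(1)$ is simple and rigid, and it has no cohomology. It follows that $H^1(W,T_W)=0$ and $\Aut_0(W)=(GL_4\times GL_4)/\C^*$.

The boundary $\Delta$ specializes to $\Delta_0$, so $(W,\Delta)$ is K-semistable by openness \cite{BLX22}. K-semistable log Fano pairs with these numerical invariants form a stack of finite type with a good moduli space \cite{ABHX20,Xu25}. Since $W$ is smooth and rigid, the pairs whose underlying variety is not $W$ form a closed substack. It does not contain the closed point $(W,\Delta_0)$. Its image in the moduli space is therefore a closed set which misses the image of $(W,\Delta_0)$, and hence also the image of the general $(W,\Delta)$. So every K-semistable degeneration of $(W,\Delta)$ has underlying variety $W$.

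Consider a nontrivial special test configuration of $(W,\Delta)$ with zero Futaki invariant. Its central fibre is K-semistable \cite[Lemma 3.1]{LWX21}. By the previous paragraph it is induced by a one-parameter subgroup $\eta=(\eta_1,\eta_2)$ of $GL_4\times GL_4$, with $\beta_\Delta(\wt_\eta)=0$. Choose coordinates which diagonalize $\eta$, and define $\Delta_0$ in these coordinates. Then $\eta$ preserves $\Delta_0$, so $\beta_{\Delta_0}(\wt_\eta)=0$ by Lemma \ref{lemm:5.3}. For a form $f$ in $u$ or in $v$, let $\mu(f)$ be the least weight of its monomials under the traceless part of the corresponding $\eta_i$. We obtain
\begin{equation}\label{eq:5.1}
0=\beta_\Delta(\wt_\eta)=\wt_\eta(\Delta_0)-\wt_\eta(\Delta)=-\tfrac12\big(\mu(Q_1)+\mu(Q_2)+\mu(G)\big).
\end{equation}

Smooth quadrics are GIT semistable, and smooth quartic surfaces are GIT stable. So none of the three terms is positive. By \eqref{eq:5.1} they all vanish, and $\eta_2$ is scalar. Moreover $Q_1$ and $Q_2$ have limits $Q_1^0$ and $Q_2^0$ under the traceless part of $\eta_1$. The discriminant $\det(aQ_1^0+bQ_2^0)=\det(aQ_1+bQ_2)$ has four distinct roots. The common stabilizer of $Q_1^0$ and $Q_2^0$ is therefore finite, and $\eta_1$ is scalar too. Thus $\eta$ preserves $\Delta$, and the test configuration is a product.

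We have shown that $(W,\Delta)$ is K-polystable. K-polystability is preserved by crepant Galois covers \cite{LZ22,Zhu21}. So $X_0$ is K-polystable, and it is K\"ahler-Einstein by \cite{CDS15,Tia15}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:1.1}]
Multiplying a test configuration by a polarized cscK manifold with no vector fields preserves the hypotheses of Theorem \ref{theo:1.3} and does not change $\Chow_k$. Part (2) thus follows from Proposition \ref{prop:5.1} and Theorem \ref{theo:1.3}, by taking products with curves of genus two.

For (1), Lemmas \ref{lemm:5.1} and \ref{lemm:5.2} and Proposition \ref{prop:5.2} show that Theorem \ref{theo:1.3} applies to the $11$-fold $X_1$. For $n\geq13$ we multiply by a smooth intersection of two quadrics of dimension $n-11$, which has no vector fields and is K\"ahler-Einstein \cite{AGP06}. The resulting Fano manifold $X$ is asymptotically Chow stable and has no K\"ahler-Einstein metric. It has no vector fields, so its automorphism group is finite and it has no K\"ahler-Ricci soliton.

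Finally, $X$ is K-semistable by openness, so its Ding functional is bounded below \cite{Li17}. Here $\xi_k=0$, and $\mathcal D^{(k)}$ is the sum of the Ding functional of the Fubini-Study metric and a positive multiple of the logarithm of the Chow norm \cite[Section 2.3]{ST19}. For large $k$ the second term is proper modulo scaling. Hence $\mathcal D^{(k)}$ attains its minimum, which is a quantized K\"ahler-Ricci soliton.
\end{proof}

\begin{thebibliography}{ABHX20}
\bibitem[ABHX20]{ABHX20} J. Alper, H. Blum, D. Halpern-Leistner and C. Xu, \emph{Reductivity of the automorphism group of K-polystable Fano varieties}, Invent. Math. 222 (2020).
\bibitem[AGP06]{AGP06} C. Arezzo, A. Ghigi and G. P. Pirola, \emph{Symmetries, quotients and K\"ahler-Einstein metrics}, J. Reine Angew. Math. 591 (2006).
\bibitem[BBGZ13]{BBGZ13} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge-Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).
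\bibitem[BN14]{BN14} R. Berman and D. Witt Nystr\"om, \emph{Complex optimal transport and the pluripotential theory of K\"ahler-Ricci solitons}, arXiv:1401.8264.
\bibitem[Ber15]{Ber15} B. Berndtsson, \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200 (2015).
\bibitem[BL22]{BL22} H. Blum and Y. Liu, \emph{Openness of uniform K-stability in families of $\Q$-Fano varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem[BLX22]{BLX22} H. Blum, Y. Liu and C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).
\bibitem[BLXZ23]{BLXZ23} H. Blum, Y. Liu, C. Xu and Z. Zhuang, \emph{The existence of the K\"ahler-Ricci soliton degeneration}, Forum Math. Pi 11 (2023).
\bibitem[BLZ22]{BLZ22} H. Blum, Y. Liu and C. Zhou, \emph{Optimal destabilization of K-unstable Fano varieties via stability thresholds}, Geom. Topol. 26 (2022).
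\bibitem[Che09]{Che09} X. X. Chen, \emph{Space of K\"ahler metrics III. On the lower bound of the Calabi energy and geodesic distance}, Invent. Math. 175 (2009).
\bibitem[CDS15]{CDS15} X. X. Chen, S. Donaldson and S. Sun, \emph{K\"ahler-Einstein metrics on Fano manifolds, I--III}, J. Amer. Math. Soc. 28 (2015).
\bibitem[DLM06]{DLM06} X. Dai, K. Liu and X. Ma, \emph{On the asymptotic expansion of Bergman kernel}, J. Differential Geom. 72 (2006).
\bibitem[DS16]{DS16} V. Datar and G. Sz\'ekelyhidi, \emph{K\"ahler-Einstein metrics along the smooth continuity method}, Geom. Funct. Anal. 26 (2016).
\bibitem[DZ12]{DZ12} A. Della Vedova and F. Zuddas, \emph{Scalar curvature and asymptotic Chow stability of projective bundles and blowups}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem[Der23]{Der23} R. Dervan, \emph{Stability conditions for polarised varieties}, Forum Math. Sigma 11 (2023).
\bibitem[Don01]{Don01} S. Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001).
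\bibitem[Don09]{Don09} S. Donaldson, \emph{Some numerical results in complex differential geometry}, Pure Appl. Math. Q. 5 (2009).
\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem[FO18]{FO18} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).
\bibitem[HL23]{HL23} J. Han and C. Li, \emph{On the Yau-Tian-Donaldson conjecture for generalized K\"ahler-Ricci soliton equations}, Comm. Pure Appl. Math. 76 (2023).
\bibitem[HL24]{HL24} J. Han and C. Li, \emph{Algebraic uniqueness of K\"ahler-Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. 28 (2024).
\bibitem[Has21]{Has21} Y. Hashimoto, \emph{Anticanonically balanced metrics and the Hilbert-Mumford criterion for the $\delta_m$-invariant of Fujita-Odaka}, arXiv:2104.12346.
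\bibitem[Ioo22]{Ioo22} L. Ioos, \emph{Balanced metrics for K\"ahler-Ricci solitons and quantized Futaki invariants}, J. Funct. Anal. 282 (2022).
\bibitem[Jia20]{Jia20} C. Jiang, \emph{Boundedness of $\Q$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem[KR14]{KR14} J. Keller and J. Ross, \emph{A note on Chow stability of the projectivization of Gieseker stable bundles}, J. Geom. Anal. 24 (2014).
\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[KPS18]{KPS18} A. Kuznetsov, Yu. Prokhorov and C. Shramov, \emph{Hilbert schemes of lines and conics and automorphism groups of Fano threefolds}, Jpn. J. Math. 13 (2018).
\bibitem[LS93]{LS93} C. LeBrun and M. Singer, \emph{Existence and deformation theory for scalar-flat K\"ahler metrics on compact complex surfaces}, Invent. Math. 112 (1993).
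\bibitem[Li17]{Li17} C. Li, \emph{Yau-Tian-Donaldson correspondence for K-semistable Fano manifolds}, J. Reine Angew. Math. 733 (2017).
\bibitem[LWX21]{LWX21} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).
\bibitem[LZ22]{LZ22} Y. Liu and Z. Zhu, \emph{Equivariant K-stability under finite group action}, Internat. J. Math. 33 (2022).
\bibitem[OSY12]{OSY12} H. Ono, Y. Sano and N. Yotsutani, \emph{An example of an asymptotically Chow unstable manifold with constant scalar curvature}, Ann. Inst. Fourier 62 (2012).
\bibitem[PS04]{PS04} D. H. Phong and J. Sturm, \emph{Scalar curvature, moment maps, and the Deligne pairing}, Amer. J. Math. 126 (2004).
\bibitem[RT07]{RT07} J. Ross and R. Thomas, \emph{A study of the Hilbert-Mumford criterion for the stability of projective varieties}, J. Algebraic Geom. 16 (2007).
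\bibitem[RTZ21]{RTZ21} Y. Rubinstein, G. Tian and K. Zhang, \emph{Basis divisors and balanced metrics}, J. Reine Angew. Math. 778 (2021).
\bibitem[ST19]{ST19} S. Saito and R. Takahashi, \emph{Stability of anti-canonically balanced metrics}, Asian J. Math. 23 (2019).
\bibitem[Sto09]{Sto09} J. Stoppa, \emph{K-stability of constant scalar curvature K\"ahler manifolds}, Adv. Math. 221 (2009).
\bibitem[S\"u\ss13]{Sus13} H. S\"u\ss, \emph{K\"ahler-Einstein metrics on symmetric Fano $T$-varieties}, Adv. Math. 246 (2013).
\bibitem[Sz\'e10]{Sze10} G. Sz\'ekelyhidi, \emph{The K\"ahler-Ricci flow and K-polystability}, Amer. J. Math. 132 (2010).
\bibitem[Tak15]{Tak15} R. Takahashi, \emph{Asymptotic stability for K\"ahler-Ricci solitons}, Math. Z. 281 (2015).
\bibitem[Tia15]{Tia15} G. Tian, \emph{K-stability and K\"ahler-Einstein metrics}, Comm. Pure Appl. Math. 68 (2015).
\bibitem[Wan02]{Wan02} X. Wang, \emph{Balance point and stability of vector bundles over a projective manifold}, Math. Res. Lett. 9 (2002).
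\bibitem[Xu25]{Xu25} C. Xu, \emph{K-stability of Fano varieties}, Cambridge Univ. Press, 2025.
\bibitem[Zha96]{Zha96} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).
\bibitem[Zhu21]{Zhu21} Z. Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. 226 (2021).
\end{thebibliography}
\end{document}
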